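# Sharp rarefaction of real algebraic hypersurfaces with large Betti numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Gaussian random real hypersurface of degree $d$ in a smooth real projective variety of dimension $n$. We prove that its total Betti number exceeds $N$ with probability $\exp(-\Theta(N^{1+2/n}/d))$, for all $N$ from just above the mean to just below the Smith–Thom bound. In particular, maximal hypersurfaces have probability at most $\exp(-cd^{n+1})$. We also prove a law of large numbers with exponential concentration for every Betti number. Finally, we show that every smooth real projective variety with a real point contains asymptotically maximal hypersurfaces.

## 1. Introduction

Let $X$ be a smooth connected projective variety of dimension $n\ge1$ with a real structure, and assume $M=\mathbb RX\neq\emptyset$. Let $(L,h)$ be a real holomorphic line bundle with a smooth real Hermitian metric of positive curvature. We give $X$ the Kähler metric defined by the curvature, and put $v=\int_Xc_1(L)^n$.

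The space $H_d=\mathbb RH^0(X,L^d)$ carries the $L^2$ norm and the associated standard Gaussian measure $\mathbb P$. For $\mathcal O(1)$ with the Fubini–Study metric this is the Kostlan ensemble. Write $Z_s\subset M$ for the real zero locus of $s\in H_d$. Betti numbers $b_i$ are taken mod 2, and $b_*=\sum b_i$. For a smooth hypersurface, the Smith–Thom inequality gives $b_*(Z_s)\le vd^n+O(d^{n-1})$.

### Previous results

*Rarefaction.* Gayet and Welschinger [GW1] proved that curves on a surface within $O(d)$ of maximality are exponentially rare in $d$. Bayraktar and Karaca [BK] improved the exponent to order $d^2$. For Kostlan polynomials, Diatta and Lerario [DL] proved $\mathbb P(b_*\ge ad^n)=O(e^{-cd})$.

For general $X$, Ancona [A1] proved $\mathbb P(b_*\ge ad^n)=O(d^{-\infty})$ for $a$ close to $v$. Within $O(d^{n-1})$ of maximality he obtained $O(e^{-c\sqrt d\log d})$, and $O(e^{-cd})$ for analytic $h$. In one variable, large deviations of the zeros have speed $d^2$ [ZZ, Bu].

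*Typical behaviour.* Each $\mathbb Eb_i$ has order $d^{n/2}$ [GW2, GW3]. Nazarov and Sodin proved a law of large numbers for $b_0$ [NS2]. Wigman [W] proved a local version for the other $b_i$ and left the global one open. Exponential concentration of $b_0$ is known for spherical harmonics [NS1], and is recorded as open for Kostlan curves in [RV].

*Existence.* A sequence of smooth hypersurfaces is *asymptotically maximal* if $b_*\sim vd^n$. Such sequences exist in projective spaces [IV], toric varieties [Be] and surfaces [GW1]. For general $X$, Ancona [A2] obtained $b_*\ge cd^n$ and stated their existence as an open problem.

### New results

**Theorem 1 (concentration).** There are constants $\beta_{i,n}>0$, for $0\le i<n$, depending only on $i$ and $n$, with the following property. For every $\varepsilon>0$ there is $c>0$ such that, for large $d$,
$$\mathbb P\Big(\big|d^{-n/2}b_i(Z_s)-\beta_{i,n}\operatorname{Vol}(M)\big|>\varepsilon\Big)\le \exp(-cd^{n/2}).$$

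Put $\beta=\operatorname{Vol}(M)\sum_i\beta_{i,n}$. Our main result is the following.

**Theorem 2 (sharp rarefaction).** For every $\varepsilon>0$ there are $c,C>0$ such that, for large $d$ and all $N$ with
$$(\beta+\varepsilon)d^{n/2}\le N\le (v-\varepsilon)d^n,$$
we have
$$\exp\big(-CN^{1+2/n}/d\big)\le\mathbb P\big(b_*(Z_s)\ge N\big)\le\exp\big(-cN^{1+2/n}/d\big).$$
In particular, $\mathbb P(b_*(Z_s)\ge ad^n)=\exp(-\Theta(d^{n+1}))$ for every $a\in(0,v)$.

The constants $\beta$ and $v$ in the range are optimal, by Theorem 1 and the Smith–Thom inequality. For exactly maximal hypersurfaces, which need not exist, we obtain only the upper bound $\exp(-cd^{n+1})$.

**Theorem 3 (existence).** For every $\varepsilon>0$ there is $C$ such that, for large $d$, some unit vector $s_0\in H_d$ has the following property. Every $s$ that defines a smooth hypersurface and satisfies $\|s-s_0\|\le e^{-Cd}$ has $b_*(Z_s)\ge(v-\varepsilon)d^n$. In particular, $(X,L)$ has an asymptotically maximal sequence of hypersurfaces.

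### Method

The arguments of [DL, A1] show that rich topology forces $s$ to be close to the discriminant. This is one small-ball condition. We show that it forces as many nearly independent conditions as there are excess critical points, up to a constant factor.

The difficulty is that critical points may cluster, or lie near a subvariety. Lemma 6 overcomes this: every interpolating set contains a subset of proportional size that is much better interpolating.

## 2. Preliminaries

Throughout, $d$ is large and $V=d^{n/2}$. Constants $c,C>0$ never depend on $d$, on $s$, or on the variables $k,\lambda,N$ below. For a polynomial $p$, let $|p|$ be the sum of the absolute values of its coefficients.

Distances, balls $B(x,r)\subset X$, derivatives and the volume "vol" refer to the Kähler metric *multiplied by $d$*. Thus $M$ has volume of order $V$. The $L^2$ norm is not rescaled, and $\|s\|_U$ denotes the norm over $U\subset X$.

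### Charts

Around each $x\in M$ choose real holomorphic coordinates $z$ on $\{|z|_\infty<r_0\}$ and a real frame $\mathsf e_x$ such that
$$|\mathsf e_x|_h^2=e^{-\varphi_x},\qquad c|z|^2\le\varphi_x\le C|z|^2.$$
All bounds can be taken uniform in $x$. Put $w=\sqrt d\,z$ and $\Pi(x,k)=\{|w|_\infty<k\}$, and write $s=Vf_x^s(w)\mathsf e_x^d$. For $1\le k\le r_0\sqrt d/10$, the submean inequality gives
$$\sup_{|w|_\infty\le9k}|f_x^s|\le e^{Ck^2}\|s\|_{\Pi(x,10k)}.\tag{1}$$
This only requires $s$ to be holomorphic on $\Pi(x,10k)$.

The submean inequality also gives $\mathbb E|s(y)|^2\le Cd^n$ on $X$. The quadratic form $\|s\|_U^2$ has eigenvalues $\mu\in[0,1]$, and $(1-\mu/2)^{-1/2}\le e^{\mu/2}$. Markov's inequality for $\exp(\|s\|_U^2/4)$ therefore yields
$$\mathbb P(\|s\|_U^2\ge t)\le\exp(C\operatorname{vol}(U)-t/4).\tag{2}$$

**Lemma 4.** For every $C_0\ge1$ there are $R\ge10$ and $C$ with the following property. Let $1\le k\le r_0\sqrt d/(2R)$, and let the polydiscs $\Pi(x_j,2Rk)$ be disjoint. For any real polynomials $p_j$ of degree at most $C_0k^2$, there is $\sigma\in H_d$ with
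$$\|\sigma\|^2\le e^{Ck^2}\sum_j|p_j|^2,\qquad \sum_j\sup_{|u|_\infty\le2}|f_{x_j}^\sigma(ku)-p_j(u)|^2\le e^{-C_0k^2}\sum_j|p_j|^2.$$

*Proof.* Take a conjugation-invariant cutoff $\chi$, equal to $1$ on the unit polydisc and supported in its double. Let $\sigma$ be the holomorphic orthogonal projection of
$$\tilde\sigma=V\sum_j\chi(w/Rk)\,p_j(w/k)\,\mathsf e_{x_j}^d.$$
It is real and satisfies the first bound. Since $\bar\partial\tilde\sigma$ is supported where $|w|_\infty\ge Rk$, Hörmander's estimate gives
$$\|\sigma-\tilde\sigma\|^2\le C(Rk)^{2n}(2R)^{2C_0k^2}e^{-cR^2k^2}\sum_j|p_j|^2,$$
with $c,C$ independent of $R$. Apply (1) to $\sigma-\tilde\sigma$ on each polydisc, sum over $j$, and take $R$ large. ∎

### A Morse function

We need an analytic substitute for $|s|_h$ on $M$. Take $L^{q_0}$ very ample and a basis $(u_i)$ of $H_{q_0}$, and put $\Sigma=\sum u_i^2$. The map $\iota=(u_iu_j/\Sigma)$ embeds $M$ as a real algebraic set contained in a cube $[-1,1]^{m_0}$.

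For a real frame $\mathsf e$ put $\Sigma_{\mathsf e}=\Sigma/\mathsf e^{2q_0}$. On $M$ we have $|\mathsf e|_h=\Sigma_{\mathsf e}^{-1/(2q_0)}e^{-\psi\circ\iota}$, for a smooth function $\psi$ on $\mathbb R^{m_0}$ independent of $\mathsf e$. Truncating its Chebyshev expansion gives polynomials $\psi_d$ of degree at most $\sqrt d$ with $\|\psi-\psi_d\|_{C^j([-2,2]^{m_0})}\le C_jd^{-2}$ for every $j$. Define
$$g_s=V^{-1}(s/\mathsf e^d)\,\Sigma_{\mathsf e}^{-d/(2q_0)}\,e^{-d\psi_d\circ\iota}.$$
This function on $M$ is defined up to a local sign, which will not matter.

In the chart at $x$ we have $g_s=f_x^se^{-\Phi}$, with $\Phi$ holomorphic. For real $w$, we have $\Phi=d\varphi_x/2+O(1/d)$ with all derivatives. Cauchy's estimates give
$$|\nabla^jg_s(x)|\le C_j\|s\|_{B(x,1)}.\tag{3}$$
By the Bernstein–Walsh inequality, the first two derivatives of $\psi_d$ are at most $e^{Ck}$ within complex distance $Ck/\sqrt d$ of $[-1,1]^{m_0}$. Hence so are the second $w$-derivatives of $\Phi$ on $\Pi(x,10k)$. Integrating,
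$$|\nabla_w\Phi|\le e^{Ck}\quad\text{on }\Pi(x,10k).\tag{4}$$

Since $L^d$ generates 2-jets, almost surely $g_s$ is Morse and has $0$ as a regular value. Let $\operatorname{Crit}$ be its critical set. For every regular value $t>0$ of $g_s^2$, Morse theory gives
$$\dim H_*(\{g_s^2\le t\},Z_s)\le\#\{a\in\operatorname{Crit}:g_s(a)^2\le t\}.\tag{5}$$
In particular, $b_*(Z_s)\le b_*(M)+\#\operatorname{Crit}$.

## 3. Interpolation

Call $A\subset[-1,1]^m$ **$(D,B)$-interpolating** if there are real polynomials $\ell_a$, for $a\in A$, with
$$\deg\ell_a\le D,\qquad|\ell_a|\le B,\qquad\ell_a(b)=\delta_{ab}\quad(b\in A).$$
Then $\#A\le(D+1)^m$. Moreover, every family $\xi=(\xi_a)_{a\in A}$ of 2-jets is realized by a polynomial $p$ with
$$\deg p\le3D+2,\qquad|p|\le\big(2(D+1)B\big)^{C(m)}|\xi|,\tag{6}$$
where $|\xi|$ is the Euclidean norm. Indeed, take $p=\sum\ell_a^3Q_a$, where $Q_a$ is the quadratic Taylor polynomial of $\xi_a/\ell_a^3$ at $a$.

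**Lemma 5.** Let $\lambda\ge1$, and let $F:\{u\in\mathbb C^m:|u|_\infty\le9\}\to\mathbb C^m$ be real holomorphic with $|F|\le e^{C_0\lambda}$. Let $A\subset[-1,1]^m$ consist of zeros of $F$ at which $|\det F'|\ge e^{-C_0\lambda}$. Then $A$ is $(C\lambda,e^{C\lambda})$-interpolating, with $C=C(m,C_0)$. If $F$ is polynomial of degree at most $D$, then $A$ is also $(mD,e^{C\lambda})$-interpolating.

*Proof.* We use the classical Bezoutian. Write $F(u)=G_a(u)(u-a)$, where $G_a(u)=\int_0^1F'(a+t(u-a))\,dt$. The function $\ell_a=\det G_a/\det F'(a)$ satisfies $\ell_a(b)=\delta_{ab}$ and is bounded by $e^{C\lambda}$ on $|u|_\infty\le4$. This proves the polynomial case.

It also shows that $A$ is $e^{-C\lambda}$-separated, so $\#A\le e^{C\lambda}$. Truncate each $\ell_a$ at degree $C'\lambda$, with $C'$ so large that its values on $A$ change by at most $1/(2\#A)$. The resulting evaluation matrix has an inverse of norm at most $2$. Applying this inverse restores exact interpolation. ∎

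**Lemma 6 (thinning).** Given $m$, $C_0\ge 1$ and $\varepsilon>0$, there are $c,D_0>0$ with the following property. If $D_0\le D\le\lambda$, then every $(C_0D,e^{C_0\lambda})$-interpolating set $A\subset[-1,1]^m$ has an $(\varepsilon D,e^{\varepsilon\lambda})$-interpolating subset with at least $c\,\#A$ points.

*Proof.* Let $\mathcal P_p$ be the space of complex forms of degree $p$ on $\mathbb C^{m+1}$. Give it the Bombieri norm, for which monomials are orthogonal and $\|\zeta^\alpha\|^2=\alpha!/p!$. This is the norm of symmetric tensors. Symmetrization is an orthogonal projection, so $\|PQ\|\le\|P\|\|Q\|$.

Put $\hat a=(1,a)/|(1,a)|$, and let $E_p:\mathcal P_p\to\mathbb C^A$ be evaluation at the points $\hat a$. Let $\mu_i$ be the eigenvalues of $E_pE_p^*$. For $t>0$ define
$$\nu_p(t)=\sum_i\frac{t\mu_i}{1+t\mu_i}=\dim\mathcal P_p-\operatorname{tr}(1+tE_p^*E_p)^{-1}.$$
We claim that, for every positive integer $K$,
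$$\nu_{Kp}(t^K)\le K^{m+1}\nu_p(t).\tag{7}$$

For a unit vector $\zeta\in\mathbb C^{m+1}$, evaluation at $\zeta$ is represented by a unit vector $k_\zeta\in\mathcal P_p$. Set
$$\kappa_p(\zeta,t)=\langle(1+tE_p^*E_p)^{-1}k_\zeta,k_\zeta\rangle=\max\Big\{|P(\zeta)|^2:\|P\|^2+t\sum_a|P(\hat a)|^2\le1\Big\}.$$
By Schur's lemma, the average of $k_\zeta k_\zeta^*$ over the sphere is $\mathrm{Id}/\dim\mathcal P_p$. Hence, for the uniform probability measure $d\zeta$,
$$\nu_p(t)=\dim\mathcal P_p\int(1-\kappa_p(\zeta,t))\,d\zeta.$$
If $P$ is admissible in the maximum for $(p,t)$, then $P^K$ is admissible for $(Kp,t^K)$. Therefore
$$1-\kappa_{Kp}(\zeta,t^K)\le1-\kappa_p(\zeta,t)^K\le K(1-\kappa_p(\zeta,t)).$$
Since $\dim\mathcal P_{Kp}\le K^m\dim\mathcal P_p$, this proves (7).

Now let $D\ge K$ and $p=\lceil C_0D/K\rceil$, so that $C_0D\le Kp\le(C_0+1)D$. Homogenizing the $\ell_a$ shows that $E_{Kp}$ has a right inverse of norm at most $e^{C_1\lambda/2}$, where $C_1$ depends only on $m$ and $C_0$. For $t=e^{C_1\lambda/K}$ we get $\nu_{Kp}(t^K)\ge\#A/2$. By (7),
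$$\nu_p(t)\ge\gamma\,\#A,\qquad\gamma=\tfrac12K^{-m-1}.$$
Let $W\subset\mathbb C^A$ be spanned by the eigenvectors of $E_pE_p^*$ with $t\mu_i\ge\gamma/2$. The other eigenvalues contribute at most $\gamma\#A/2$ to $\nu_p(t)$, so $r=\dim W\ge\gamma\#A/2$.

Write a basis of $W$ as the columns of a matrix. Choose a set $A'\subset A$ of $r$ rows whose minor has maximal modulus. By Cramer's rule, for each $a\in A'$ some vector of $W$ equals $\delta_a$ on $A'$ and has all entries of modulus at most $1$. This vector is $E_pP_a$ for some $P_a$ with $\|P_a\|^2\le2t\#A/\gamma$.

The polynomials $\operatorname{Re}P_a(1,u)/|(1,a)|^p$ interpolate on $A'$. Their degrees are at most $(C_0+1)D/K$, and their coefficient norms are at most $(m+1)^{p/2}(2t\#A/\gamma)^{1/2}$. Choose first $K$ and then $D_0$ large. ∎

## 4. The upper bound

Fix a small $\eta=\eta(n)\in(0,1)$, to be specified in Lemma 8. For $a\in\operatorname{Crit}$ put
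$$\Delta(a)=\min\big(|g_s(a)|,\,|\det\nabla^2g_s(a)|\big),$$
and define
$$\mathcal T_\lambda=\{a\in\operatorname{Crit}:\ \Delta(a)\ge e^{-\lambda},\ \|s\|_{B(a,\sqrt\lambda)}^2\le e^{\eta\lambda}\}.$$
Almost surely, every critical point lies in $\mathcal T_\lambda$ for all large $\lambda$.

Call a finite set $A\subset M$ **$\lambda$-free** if every family $\xi$ of 2-jets at $A$ is realized by some $g_\sigma$, with $\sigma\in H_d$ and $\|\sigma\|\le e^{\eta\lambda}|\xi|$. Equivalently, the covariance matrix of the random 2-jets at $A$ is at least $e^{-2\eta\lambda}\mathrm{Id}$. This property does not depend on $s$.

**Proposition 7.** There are $c,C,\lambda_0$ such that, for all $s$ and all $\lambda\ge\lambda_0$:

(a) every ball of radius $4\sqrt\lambda$ contains at most $C\lambda^n$ points of $\mathcal T_\lambda$, and $\#\mathcal T_\lambda\le CV\lambda^{n/2}$;

(b) every $A\subset\mathcal T_\lambda$ has a $\lambda$-free subset with at least $c\,\#A$ points.

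*Proof.* We treat large $\lambda$ algebraically, and the remaining values locally.

**Case 1: $\lambda\ge\Lambda d$, where $\Lambda$ is a large constant.** Here $B(a,\sqrt\lambda)=X$, so we may assume $\|s\|\le e^\lambda$.

Cover $M$ by finitely many small compact sets $M_0\subset M$. Each lies in an affine open set $U=\{\tau\ne0\}$, with $\tau\in H_b$ for some $b$. We can arrange the following.

* On $U$ we have $\Sigma\neq0$, a real regular frame $\mathsf e$ of $L$, and a real regular frame $\partial_1,\dots,\partial_n$ of the tangent bundle.
* There is a closed real embedding $y:U\to\mathbb C^m$ with $y(M_0)\subset[-1,1]^m$. After replacing $\tau$ by a power, every $y_i\tau$ is a global section.
* There are real polynomials $G_1,\dots,G_{m-n}$ vanishing on $y(U)$, with independent differentials on $y(M_0)$.
* Every large $d$ can be written $b\ell+r$, with $r$ in a fixed finite set and with a section $\tau_r\in H_r$ that has no zero on $M_0$.

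It suffices to treat the points in one $M_0$.

We first show that $f=s/\mathsf e^d$ is a real polynomial in $y$ of degree at most $Cd$ and coefficient norm at most $e^{Cd}\|s\|$. Choose finitely many real homogeneous generators of the ring $\bigoplus_j H^0(X,L^j)$. They map the total space of $L^*$ onto an affine weighted cone. The section $s$ is a regular function on this cone, bounded by $e^{Cd}\|s\|$ inside the polydisc of radius $3$.

By Cartan's Theorem B and the open mapping theorem, $s$ extends to that polydisc, with bound $Ce^{Cd}\|s\|$ on the polydisc of radius $2$. Take the weighted homogeneous part of degree $d$ of the extension, and the real parts of its coefficients. This expresses $s$ as a polynomial in the generators, of degree at most $d$ and norm at most $e^{Cd}\|s\|$. In the frame $\mathsf e$ the generators are fixed polynomials in $y$, so the assertion follows.

Consequently, the functions
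$$F_i=\partial_if-d\cdot f\cdot\Big(\frac{\partial_i\Sigma_{\mathsf e}}{2q_0\Sigma_{\mathsf e}}+\partial_i(\psi_d\circ\iota)\Big)$$
are polynomials in $y$ of degree at most $Cd$ and norm at most $e^{C\lambda}$. Near $M_0$ in $M$, they equal $\partial_ig_s$ times a common factor of size $e^{O(d)}$. So the points of $\mathcal T_\lambda\cap M_0$ are zeros of $(F,G)$ with Jacobian of modulus at least $e^{-C\lambda}$.

By Lemma 5 they form a $(Cd,e^{C\lambda})$-interpolating set, with $C$ independent of $\Lambda$. Polynomials of degree at most $Cd$ restrict to a space of dimension $O(d^n)$ on $U$. Hence $\#\mathcal T_\lambda\le Cd^n$, which gives (a).

By Lemma 6, a fixed proportion of $A\cap M_0$ is $(\varepsilon d,e^{\varepsilon\lambda})$-interpolating. Take $\varepsilon$ so small that $3\varepsilon d+2\le\ell$. If $\deg p\le\ell$, then $\sigma=p(y)\tau^\ell\tau_r$ lies in $H_d$ and satisfies
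$$\|\sigma\|\le e^{Cd}|p|,\qquad g_\sigma=p(y)\,g_{\tau^\ell\tau_r}.$$
The 2-jets of $1/g_{\tau^\ell\tau_r}$ on $M_0$ are at most $e^{Cd}$. By (6), we can realize any jets $\xi$ on our subset with $\|\sigma\|\le e^{Cd+C\varepsilon\lambda}|\xi|$, where $C$ is independent of $\varepsilon$ and $\Lambda$. Taking $\varepsilon$ small and $\Lambda$ large proves (b).

**Case 2: $\lambda_0\le\lambda<\Lambda d$, with $\Lambda$ now fixed.** Put $k=\theta\sqrt\lambda$, where $\theta>0$ is a small constant. We choose $\lambda_0$ after $\theta$, so that $k\ge1$.

Cover $M$ by $O(V/k^n)$ polydiscs $\Pi(x_j,k)$ with $ck$-separated centres $x_j\in M$. If $\Pi(x_j,k)$ contains a point $a\in\mathcal T_\lambda$, then $\Pi(x_j,10k)\subset B(a,\sqrt\lambda)$. Write $f=f_{x_j}^s$. By (1) and (4), Lemma 5 applies to
$$F(u)=(\nabla f-f\nabla\Phi)(ku)=(e^\Phi\nabla g_s)(ku).$$
Thus $\mathcal T_\lambda\cap\Pi(x_j,k)$ is $(C\lambda,e^{C\lambda})$-interpolating in the $n$ coordinates $u=w/k$. It has at most $C\lambda^n$ points, which gives (a).

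Partition $A$ into sets $A_j\subset\Pi(x_j,k)$. Lemma 6, with $D=\lambda$ and $\varepsilon=\theta^2$, gives $(k^2,e^{k^2})$-interpolating sets $A_j'\subset A_j$ with $\#A_j'\ge c\,\#A_j$.

Let $C_0\ge5$ be a large constant, independent of $\theta$, and let $R$ be given by Lemma 4. We require $\theta\sqrt\Lambda\le r_0/(2R)$. Each $\Pi(x_j,2Rk)$ meets boundedly many others. So some disjoint subfamily carries a fixed proportion of the points of $\bigcup A_j'$. Call the set of these points $A'$.

Let $\xi$ be a family of 2-jets at $A'$. Passing between jets of $g$ and jets of $f(ku)$ costs a factor $e^{Ck^2}$ in either direction. By (6), the required jets of $f(ku)$ are realized by polynomials $p_j$ of degree at most $5k^2$, with $\sum|p_j|^2\le e^{Ck^2}|\xi|^2$.

Lemma 4 gives a section of norm at most $e^{C'k^2}|\xi|$ whose jets differ from $\xi$ by at most $e^{(C-C_0/2)k^2}|\xi|$. Here $C$ is independent of $C_0$ and $\theta$, and $C'$ is independent of $\theta$. Fix $C_0$ so that the error is at most $|\xi|/2$. Iterating on the error realizes $\xi$ exactly, with norm at most $2e^{C'\theta^2\lambda}|\xi|$. For small $\theta$ and large $\lambda_0$, the set $A'$ is therefore $\lambda$-free. ∎

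**Lemma 8.** Let $\eta=\eta(n)$ be small enough and $\lambda_0$ large enough. For $\lambda\ge\lambda_0$ and any integer $p\ge1$, the probability that $\mathcal T_\lambda$ contains a $\lambda$-free set of $p$ points, all with $\Delta\le e^{-\lambda/2}$, is at most $(Ve^{-\eta\lambda}/p)^p$.

*Proof.* In this proof, constants in exponents depend only on $n$. Put $\rho=e^{-\lambda/2}$, and fix a $\rho$-net of $M$ with at most $CV\rho^{-n}$ points. Let $A$ be a set as in the statement. Move each of its points to a nearest net point, obtaining a set $A^*$.

Freeness and (3) show that $A$ is $ce^{-\eta\lambda}$-separated. Thus $\#A^*=p$, and the balls $B(a,2)$, for $a\in A$, overlap at most $Ce^{n\eta\lambda}$ times. Identify jets at nearby points by parallel transport. By (3), the 2-jet evaluation operators on $H_d$ at $A$ and at $A^*$ differ in norm by at most
$$C\rho e^{n\eta\lambda/2}\le\tfrac12e^{-\eta\lambda}.$$
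So $A^*$ belongs to the deterministic family of $p$-subsets of the net whose jet covariance is at least $\frac14e^{-2\eta\lambda}\mathrm{Id}$. For each member of this family, the joint density of the jets is at most $e^{C\eta\lambda p}$.

By (3), the derivatives of $g_s$ of order at most $3$ are bounded by $e^{\eta\lambda}$ within distance $1$ of $A$. Hence the jet at each point of $A^*$ has size at most $e^{C\eta\lambda}$ and satisfies
$$|\nabla g_s|\le\rho e^{C\eta\lambda},\qquad\min(|g_s|,|\det\nabla^2g_s|)\le\rho e^{C\eta\lambda}.$$
The set of such jets has Lebesgue measure at most $\rho^{n+1/n}e^{C\eta\lambda}$. For the determinant condition, note that $t\mapsto\det(S+t\,\mathrm{Id})$ is monic of degree $n$. Its modulus is therefore at most $\delta$ on a set of length at most $2n\delta^{1/n}$.

By a union bound, the probability is at most
$$\Big(\frac{CV\rho^{-n}}p\Big)^p\big(\rho^{n+1/n}e^{C\eta\lambda}\big)^p=\Big(\frac{CV}p\,e^{C\eta\lambda-\lambda/(2n)}\Big)^p.$$
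Take $\eta$ small and $\lambda_0$ large. ∎

**Proposition 9.** There are $c,\lambda_0>0$ such that, for $\lambda\ge\lambda_0$ and $N\ge Ve^{-\eta\lambda/4}$,
$$\mathbb P\big(\#(\operatorname{Crit}\setminus\mathcal T_\lambda)\ge N\big)\le e^{-c\lambda N}.$$

*Proof.* We may assume that $N$ is a positive integer. Under the same hypotheses, we first prove
$$\mathbb P\big(\#(\mathcal T_\lambda\setminus\mathcal T_{\lambda/2})\ge N\big)\le e^{-c\lambda N}.\tag{8}$$
On this event, one of two things happens.

The first possibility is that at least $N/2$ points of $\mathcal T_\lambda$ have $\Delta<e^{-\lambda/2}$. By Proposition 7(b) and Lemma 8 with $p=\lceil cN\rceil$, this has probability at most $e^{-\eta\lambda p/2}$.

Otherwise, at least $N/2$ points $a\in\mathcal T_\lambda$ have $\|s\|^2_{B(a,\sqrt{\lambda/2})}>e^{\eta\lambda/2}$. By Proposition 7(a), we can select $p=\lceil cN\lambda^{-n}\rceil$ of them that are $4\sqrt\lambda$-separated. Move these points to a fixed unit net of $M$. We obtain $p$ disjoint balls of radius $\sqrt\lambda$, centred on the net, whose union $U$ has $\|s\|_U^2\ge pe^{\eta\lambda/2}$. By (2), the probability is at most
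$$(CV/p)^p\exp\big(Cp\lambda^n-\tfrac14pe^{\eta\lambda/2}\big)\le\exp\big(-\tfrac18pe^{\eta\lambda/2}\big)\le e^{-\lambda N},$$
where we used $CV/p\le e^\lambda$. This proves (8).

Almost surely, $\operatorname{Crit}\setminus\mathcal T_\lambda$ is covered by the sets $\mathcal T_{2^j\lambda}\setminus\mathcal T_{2^{j-1}\lambda}$, for $j\ge1$. If it has at least $N$ points, then for some $j$ the $j$-th set has at least $N/(2j^2)$ points. Since $N/(2j^2)\ge Ve^{-\eta2^j\lambda/4}$, we may apply (8). The total probability is at most
$$\sum_{j\ge1}\exp\big(-c\,2^j\lambda N/(2j^2)\big)\le e^{-c'\lambda N}.\qquad∎$$

**Corollary 10.** There are $c,C_1>0$ such that, for $N\ge C_1V$, both $\mathbb P(\#\operatorname{Crit}\ge N)$ and $\mathbb P(b_*(Z_s)\ge N)$ are at most $\exp(-cN^{1+2/n}/d)$.

*Proof.* Take $\lambda=c(N/V)^{2/n}=cN^{2/n}/d$, with $c$ so small that Proposition 7(a) gives $\#\mathcal T_\lambda\le N/3$. For $C_1$ large we have $\lambda\ge\lambda_0$ and $b_*(M)\le N/3$. Apply Proposition 9 with $N/3$, and use (5). ∎

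## 5. Proof of Theorem 1

### Concentration

We follow the isoperimetric scheme of [NS1]. Stability of the Betti numbers will come from Proposition 9 and from piecewise polynomial approximation, in the spirit of [B+].

Identify $M$ with $\iota(M)\subset\mathbb R^{m_0}$. A *cell* is a nonempty intersection of $M$ with a closed cube of the Euclidean grid of side $d^{-1/2}$. There are $O(V)$ cells. For a cell $Q$, let $E_Q(s)$ be the squared $L^2$ norm of $s$ on a neighbourhood of $Q$ in $X$ of large fixed radius. These neighbourhoods have bounded overlap.

Fix $\varepsilon>0$. Choose $\lambda\ge\lambda_0$ with $e^{-\eta\lambda/4}\le\varepsilon$, and put $\delta=e^{-2\lambda}/10$. Let $\mathcal G$ be the set of generic sections satisfying
$$\#\{a\in\operatorname{Crit}:g_s(a)^2\le8\delta\}\le\varepsilon V,\qquad\sum_QE_Q(s)\le C_2V.$$
For $C_2$ large, Proposition 9 and (2) give $\mathbb P(\mathcal G)\ge1-e^{-cV}$.

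**Claim.** There is $\rho>0$ such that, if $s,s'\in\mathcal G$ and $\|s-s'\|\le\rho\sqrt V$, then $|b_i(Z_s)-b_i(Z_{s'})|\le3\varepsilon V$.

Call $Q$ *bad* if $\sup_Q|g_s^2-g_{s'}^2|>\delta$. By (3), this supremum is at most $CE_Q(s-s')^{1/2}E_Q(s+s')^{1/2}$. By Cauchy–Schwarz, there are at most $C\rho V/\delta$ bad cells.

Extend $g_s^2$ to the grid cubes by nearest-point projection. After rescaling a cube to unit size, the $C^{2m_0}$ norm of the extension is at most $CE_Q(s)$. Jackson's theorem gives polynomials $p_Q$ with
$$\sup_Q|p_Q-g_s^2|\le\delta,\qquad\deg p_Q\le C_\delta(1+E_Q(s))^{1/(2m_0)}.$$
Define the compact semialgebraic sets
$$Y_1=\bigcup_Q\big(Q\cap\{p_Q\le\delta\}\big),\qquad Y_2=\bigcup_Q\big(Q\cap\{p_Q\le6\delta\}\big).$$
Let $Y_1^-$ be the first union taken only over cells that are not bad. Let $Y_2^+$ be $Y_2$ together with all bad cells. For regular values $t\in[7\delta,8\delta]$ and $t'\in[3\delta,4\delta]$, we have
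$$Z_s\subset Y_1\subset Y_2\subset\{g_s^2\le t\},\qquad Y_1^-\subset\{g_{s'}^2\le t'\}\subset Y_2^+.$$
Write $r(\cdot,\cdot)$ for the rank of the map on $H_i$ induced by an inclusion. By (5),
$$r(Y_1,Y_2)\ge b_i(Z_s)-\varepsilon V,\qquad r(Y_1^-,Y_2^+)\le b_i(Z_{s'})+\varepsilon V.$$
The exact sequences of pairs give
$$r(Y_1,Y_2)-r(Y_1^-,Y_2^+)\le\dim H_*(Y_1,Y_1^-)+\dim H_*(Y_2^+,Y_2).\tag{9}$$

To bound the right side, add the pieces indexed by bad cells one at a time. Adding a piece $S\subset Q$ to a set $Y$ contributes at most $b_*(S)+b_*(S\cap Y)$. Both $S$ and $S\cap Y$ are unions of boundedly many sets, each defined by boundedly many non-strict polynomial inequalities. The only polynomials of unbounded degree involved are the $p_{Q'}$ with $Q'\cap Q\neq\emptyset$.

By the Thom–Milnor bound [Mi] and Mayer–Vietoris, such a set has total Betti number $O(D^{m_0})$ when the degrees are at most $D$. So the right side of (9) is at most
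$$C_\delta\sum_{Q\text{ bad}}\ \sum_{Q'\cap Q\ne\emptyset}(1+E_{Q'}(s))^{1/2}\le C_\delta'\sqrt\rho\,V.$$
This is at most $\varepsilon V$ for small $\rho$. Exchanging $s$ and $s'$ completes the proof of the claim.

Let $\mathfrak m$ be a median of $b_i(Z_s)$. The sets $\mathcal G\cap\{b_i\le\mathfrak m\}$ and $\mathcal G\cap\{b_i\ge\mathfrak m\}$ each have probability at least $1/4$. By the Gaussian isoperimetric inequality, their $\rho\sqrt V$-neighbourhoods have probability at least $1-e^{-cV}$. Thus
$$\mathbb P(|b_i-\mathfrak m|>3\varepsilon V)\le3e^{-cV}.$$
Corollary 10 shows that $b_i/V$ is uniformly integrable, so $\mathfrak m=\mathbb Eb_i+o(V)$.

### Convergence of the mean

In normal coordinates on $M$, the covariance of $g_s$ converges to $e^{-|w-w'|^2/2}$ in $C^\infty_{\rm loc}$, uniformly in the centre. This is the standard near-diagonal limit of the Bergman kernel [MM]. Hence $g_s$ converges locally in law, in $C^\infty$, to the Bargmann–Fock field $g_\infty$.

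Fix $\gamma>0$ and a smooth convex body $K$ in the open unit cube of $\mathbb R^n$, of volume at least $1-\gamma$. Take $R\ge1/\gamma$ so large that $\partial(RK)$ has principal curvatures at most $1$. By tiling finitely many disjoint, almost isometric charts, we obtain
$$J=(1+O(\gamma))\operatorname{Vol}(M)V/R^n$$
disjoint copies $K_j$ of $RK$ in normal coordinates. The closure $\Omega$ of their complement has volume $O(\gamma V)$, and its boundary has area $O(\gamma V)$. Also $b_*(\Omega)+b_*(\partial\Omega)=O(1+J)$.

By the Kac–Rice formula, $g_s|_\Omega$ and $g_s|_{\partial\Omega}$ have $O(\gamma V)$ critical points on average. Morse theory with boundary and Mayer–Vietoris now give
$$\mathbb E\Big|b_i(Z_s)-\sum_jb_i(Z_s\cap K_j)\Big|\le\mathbb E\big[b_*(Z_s\cap\Omega)+b_*(Z_s\cap\partial\Omega)\big]\le C\gamma V.$$

Almost surely, the zero set of $g_\infty$ is regular and transverse to $\partial(RK)$. So $b_i(Z_s\cap K_j)$ converges in law to $b_i(\{g_\infty=0\}\cap RK)$. It is bounded by $1$ plus the number of interior and boundary critical points. That number converges in law and, by Kac–Rice, its expectation converges to that of the limit. It is therefore uniformly integrable. Hence $\mathbb Eb_i(Z_s\cap K_j)$ converges, uniformly in $j$.

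All limit points of $\mathbb Eb_i(Z_s)/(V\operatorname{Vol}M)$ thus lie within $C\gamma$ of $R^{-n}\mathbb Eb_i(\{g_\infty=0\}\cap RK)$. Letting $\gamma\to0$ shows that the limit $\beta_{i,n}$ exists and is independent of $(X,L,h)$. It is positive by the bound $\mathbb Eb_i\ge cV$ of [GW2]. ∎

## 6. The lower bound at intermediate scales

We use a quantitative form of the barrier method of [NS1, GW2].

**Proposition 11.** There are $c_0,C>0$ such that $\mathbb P(b_0(Z_s)\ge N)\ge\exp(-CN^{1+2/n}/d)$ for $V\le N\le c_0d^n$.

*Proof.* Let $1\le k\le c\sqrt d$ and $\ell=\lfloor k^2\rfloor$. With $T_\ell$ the Chebyshev polynomial, put
$$p(u)=\sum_{i=1}^nT_\ell(u_i)^2-\tfrac12.$$
Then $|p|\le e^{Ck^2}$. The extrema of $T_\ell$ divide $[-1,1]^n$ into $\ell^n$ boxes. We have $p\ge1/2$ on the boundary of each box, and $p=-1/2$ at an interior point. So a continuous function at uniform distance less than $1/2$ from $p$ has a component of its zero set inside each box.

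Apply Lemma 4, with $C_0$ large, to $J\asymp V/k^n$ disjoint polydiscs, with all $p_j=p$. We obtain $\sigma$ with $\|\sigma\|^2\le Je^{2C_1k^2}$ for some constant $C_1$. For at least half of the indices $j$, we have $|f_{x_j}^\sigma(ku)-p(u)|\le1/4$ on $[-1,1]^n$. Put $s_1=e^{-C_1k^2}\sigma$.

Let $a_{j,\alpha}(s)$ be the Taylor coefficients of $f_{x_j}^s(ku)$. Let $\mathcal K$ be the symmetric set of sections satisfying
$$|a_{j,\alpha}|\le2^{-n-3-|\alpha|}e^{-C_1k^2}\quad\text{for all }j,\alpha.$$
Every section in $s_1+\mathcal K$ has at least $J\ell^n/2\ge cVk^n$ components.

By (1) and Cauchy's estimates, $a_{j,\alpha}$ has standard deviation at most $e^{Ck^2}4^{-|\alpha|}$. Šidák's inequality [S] says that an intersection of symmetric slabs has Gaussian measure at least the product of their measures. For a standard normal variable $\xi$, it gives
$$\mathbb P(\mathcal K)\ge\prod_{j,\alpha}\mathbb P\big(|\xi|\le2^{|\alpha|}e^{-Ck^2}\big)\ge\exp(-CJk^{2n+2}).$$
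Indeed, for each $j$ there are $O(k^{2n})$ factors with $|\alpha|\le C'k^2$, each at least $e^{-Ck^2}$. The product of the remaining factors is bounded below.

Since $\mathcal K$ is symmetric,
$$\mathbb P(s_1+\mathcal K)\ge e^{-\|s_1\|^2/2}\,\mathbb P(\mathcal K)\ge\exp(-CVk^{n+2}).$$
Take $k=C(N/V)^{1/n}$. ∎

## 7. Proof of Theorem 3

We use a toric degeneration to find about $vq^n$ regions in which sections of $L^q$ behave like projective coordinates. We then place a nearly maximal hypersurface in each region, in the spirit of Viro's patchworking. A Chebyshev substitution, as in Chmutov's construction, makes the result stable under perturbations of size $e^{-Cd}$.

Fix $x_0\in M$ and $\varepsilon\in(0,1)$.

**Lemma 12.** There are an integer $q$, a finite set $\Gamma$, and a family $\mathcal S$ of at least $(1-\varepsilon)vq^n$ distinct $(n+1)$-subsets of $\Gamma$, with the following property. For every $\delta\in(0,1)$ and every neighbourhood of $x_0$ in $M$, there are sections $\sigma_\alpha\in H_q$, for $\alpha\in\Gamma$, and disjoint closed cubes $Q_S$ embedded in that neighbourhood, such that for each $S=\{\alpha_0,\dots,\alpha_n\}\in\mathcal S$:

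* the functions $x_i=\sigma_{\alpha_i}/\sigma_{\alpha_0}$ map $Q_S$ diffeomorphically onto $[1,3]^n$, and $\sigma_{\alpha_0}\neq0$ on $Q_S$;
* in these coordinates, $\|\sigma_\alpha/\sigma_{\alpha_0}\|_{C^1}\le\delta$ for all $\alpha\notin S$.

*Proof.* Choose real algebraic local coordinates $z$ and a real frame at $x_0$. Let $\Gamma=\Gamma_q\subset\mathbb N^n$ be the set of lexicographically smallest exponents of nonzero sections of $L^q$. Then $\#\Gamma=\dim H_q\sim vq^n/n!$. The set $\Gamma$ lies in $q\mathcal O$, where $\mathcal O$ is the Okounkov body. This is a convex body of volume $v/n!$ by [LM, Theorem A].

Thus $\Gamma$ contains all but $o(q^n)$ of the lattice points of $q\mathcal O$. For large $q$, at least $(1-\varepsilon)vq^n/n!$ unit lattice cubes have all their vertices in $\Gamma$. Fix such a $q$, and an integer $B$ with $\Gamma\subset[0,B-1]^n$.

The hyperplanes $y_i=a$ and $y_i-y_j=a$, for integers $|a|\le B$, cut each of these cubes into $n!$ unimodular simplices. Let $\mathcal S$ consist of their vertex sets. Let $\nu$ be the sum of the absolute values of the affine forms defining the hyperplanes. If $\nu_S$ is the affine function that agrees with $\nu$ on $S$, then $\nu>\nu_S$ on $\Gamma\setminus S$.

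First consider the model functions $t^{\nu(\alpha)}\zeta^\alpha$ on $\mathbb R_{>0}^n$. For each $S$, the corresponding ratios $x_i$ are global coordinates on this orthant. If $\alpha=\alpha_0+\sum c_i(\alpha_i-\alpha_0)$, then the ratio corresponding to $\alpha$ is
$$t^{\nu(\alpha)-\nu_S(\alpha)}\prod_ix_i^{c_i}.$$
Fix $t>0$ so small that, for every $S$ and every $\alpha\notin S$, this has $C^1$ norm less than $\delta/2$ on $[1/2,4]^n$.

For each $\alpha\in\Gamma$, choose a section with expansion $z^\alpha$ plus lexicographically larger terms. Taking its real part, we may assume that it is real. Put $w_i=B^{n-i}$. Then $\langle w,\alpha'-\alpha\rangle\ge1$ whenever $\alpha'\in\mathbb N^n$ is lexicographically larger than $\alpha\in\Gamma$.

Multiply the chosen section by $t^{\nu(\alpha)}\rho^{-\langle w,\alpha\rangle}$, and call the result $\sigma_\alpha$. In the coordinates $\zeta$ given by $z_i=\rho^{w_i}\zeta_i$, it converges to $t^{\nu(\alpha)}\zeta^\alpha$ as $\rho\to0$, locally uniformly with all derivatives. Both properties follow for small $\rho$, and the cubes shrink to $x_0$.

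The cubes are disjoint, because on $Q_S$ the set $S$ indexes the $n+1$ largest of the $|\sigma_\alpha|$. ∎

*The local model.* By [IV], there are smooth real hypersurfaces $Z\subset\mathbb RP^n$ of degree $m$ with $b_*(Z)\sim m^n$ as $m\to\infty$. Choose a generic hyperplane $H$ at infinity, and let $W$ be the intersection of $Z$ with a large closed affine ball.

The rest of $Z$ retracts onto $Z\cap H$, and $\partial W$ is a double cover of $Z\cap H$. Both therefore have total Betti number $O(m^{n-1})$. By Mayer–Vietoris, we can fix $m$ so large that
$$b_*(W)-b_*(\partial W)\ge(1-\varepsilon)(m+n+1)^n.\tag{10}$$
After scaling, $W=\{P=0\}\cap\{|x|\le1/2\}$ for a real polynomial $P$ of degree $m$. Its zero set is regular and transverse to the boundary sphere.

Put
$$P_\ell(x)=P\big(T_\ell(x_1-2),\dots,T_\ell(x_n-2)\big).$$
Then $|P_\ell|\le C_P^\ell$, where $C_P$ denotes a constant depending only on $P$. Let $\tilde P_\ell$ be the homogenization of $P_\ell$ in degree $m\ell$.

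The inverse branches of $T_\ell$ give $\ell^n$ disjoint copies of the ball $\{|x|\le1/2\}$ in $(1,3)^n$. These branches have derivatives bounded independently of $\ell$. So there is $c_P>0$, independent of $\ell$, with the following property. Every smooth function within $c_P$ of $P_\ell$ in $C^1([1,3]^n)$ has zero set diffeomorphic to $W$ in each of these balls.

*Gluing.* Write $d=q\ell(m+n+1)+r$, with $r$ in a fixed finite set of large integers. For each such $r$, choose $\tau_r\in H_r$ not vanishing at $x_0$. Apply Lemma 12 in a neighbourhood where no $\tau_r$ vanishes, and define
$$s_1=\tau_r\sum_{S\in\mathcal S}\Big(\prod_{\alpha\in S}\sigma_\alpha\Big)^\ell\,\tilde P_\ell(\sigma_{\alpha_0},\dots,\sigma_{\alpha_n})\in H_d.$$

On $Q_S$, divide by the nonvanishing section $\pi_S=\tau_r(\prod_{\alpha\in S}\sigma_\alpha)^\ell\sigma_{\alpha_0}^{m\ell}$. The term indexed by $S$ becomes $P_\ell$. Every other term contains a factor $(\sigma_\alpha/\sigma_{\alpha_0})^\ell$ with $\alpha\notin S$. Since the $C^1$ norm is submultiplicative,
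$$\|s_1/\pi_S-P_\ell\|_{C^1}\le\#\mathcal S\,(C_P\delta)^\ell.$$
Fix $\delta$ with $C_P\delta<1$. The error then tends to $0$, and the $\sigma_\alpha$ and $Q_S$ are independent of $d$. Consequently $\|s_1\|\le e^{Cd}$, and $\|s/\pi_S\|_{C^1(Q_S)}\le e^{Cd}\|s\|$ for all $s\in H_d$.

Put $s_0=s_1/\|s_1\|$. If $C'$ is large and $\|s-s_0\|\le e^{-C'd}$, then $Z_s$ contains $\#\mathcal S\,\ell^n$ disjoint copies of $W$, of codimension zero. When $Z_s$ is smooth, Mayer–Vietoris and (10) give
$$b_*(Z_s)\ge\#\mathcal S\,\ell^n\big(b_*(W)-b_*(\partial W)\big)\ge(1-\varepsilon)^2v(d-r)^n.$$
Since $\varepsilon$ is arbitrary, this proves the first assertion of Theorem 3. Smooth hypersurfaces are dense in $H_d$. Letting $\varepsilon\to0$ slowly with $d$ therefore gives an asymptotically maximal sequence. ∎

## 8. Proof of Theorem 2

For $N\ge C_1V$, the upper bound is Corollary 10. For $(\beta+\varepsilon)V\le N\le C_1V$, it follows from Theorem 1, because then $N^{1+2/n}/d\asymp V$.

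For $N\le c_0d^n$, the lower bound is Proposition 11, applied to $\max(N,V)$. Suppose finally that $c_0d^n\le N\le(v-\varepsilon)d^n$. By Theorem 3, the event $\{b_*(Z_s)\ge N\}$ contains almost all of a ball of radius $e^{-Cd}$ centred at a unit vector. Since $\dim H_d=O(d^n)$, this ball has Gaussian measure at least $\exp(-C'd^{n+1})$. In this range $d^{n+1}\asymp N^{1+2/n}/d$, which completes the proof. ∎
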